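\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\e{\varepsilon}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\fm{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\hW{\widehat W}
\def\ul{\mathrm{ul}}
\def\BL{\mathrm{BL}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{system}{Particle system}

\title{Newtonian particles with rare random pairings and the Lenard--Balescu equation}
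\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the nonlinear Lenard--Balescu equation, with its dynamical screening and on its kinetic time scale, from a system of $N$ interacting particles. The particles obey Newton's equations with a smooth mean-field potential in a large periodic box of side $L$. At time intervals of order $L$ they are split into random pairs, and the partners exchange their velocities. An exchange alters neither the force field nor the velocity distribution, so the whole relaxation is produced by the Newtonian forces. For $(\log N)^2\ll L\le N^{1/1000}$, the empirical velocity distribution follows the Lenard--Balescu solution with error $O((\log N)^2/L)$ on every bounded interval on which that solution is smooth and Penrose stable. No closeness to equilibrium is required. We also obtain the screened Fokker--Planck equation for a tagged particle. The proof combines concentration for random pairings, Landau damping between two pairings, and a lattice Plancherel inequality that prevents a loss of derivatives in the dielectric function. The problem without the exchanges remains open.
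\end{abstract}

\section{Introduction}

The subject of this paper is the spatially homogeneous Lenard--Balescu equation
\begin{equation}\label{eq:LB}
\partial_\tau f=\nabla_v\cdot\int_{\R^3}B(v,v-v_*;f)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\,dv_*
\end{equation}
for a probability density $f(\tau,\cdot)$ on the velocity space $\R^3$. Its kernel is
\begin{equation}
B(v,w;f)=\pi\int_{\R^3}k\otimes k\,\frac{\hW(k)^2\,\delta(k\cdot w)}{|D_f(k,e\cdot v)|^2}\,\frac{dk}{(2\pi)^3},
\qquad e:=\frac{k}{|k|}.
\end{equation}
Here $W$ is the interaction potential, $\hW(k)=\int W(x)e^{-ik\cdot x}dx$, and
\begin{equation}\label{eq:D}
D_f(k,\zeta)=1+\hW(k)\int_0^\infty \sigma e^{i\zeta\sigma}\hat f(\sigma e)\,d\sigma,\qquad \im\zeta\ge0,
\end{equation}
is the dielectric function. If $D_f$ is replaced by $1$, then \eqref{eq:LB} becomes the Landau--Coulomb equation. The dependence of $D_f$ on $f$ expresses that each collision is screened by all the other particles.

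The equation was obtained formally by Lenard \cite{Lenard} and Balescu \cite{Balescu} as the long-time description of Newton's equations
\begin{equation}\label{eq:newton}
\dot X_j=V_j,\qquad \dot V_j=-\frac1n\sum_{l=1}^N\nabla W_L(X_j-X_l),\qquad n=\frac{N}{L^3}.
\end{equation}
The positions lie in $(\R/L\Z)^3$, and $W_L=\sum_{z\in\Z^3}W(\cdot+Lz)$. The prediction is that, when the density $n$ and the side $L$ are large, the velocity distribution at time $t=n\tau$ is close to $f(\tau)$; see \cite{NVW,DSR}. Well-posedness of \eqref{eq:LB} for smooth potentials was proved by Duerinckx and Winter \cite{DW}. An inhomogeneous version is treated in \cite{JN}, and a numerical method in \cite{CGMT}.

Justifying this prediction is an old open problem. For the system \eqref{eq:newton}, Duerinckx and Saint-Raymond \cite{DSR} identified the linearized operator near equilibrium at times $t\sim n^r$, $r<1/18$. Duerinckx \cite{Due} identified the nonlinear operator at times $t\ll\log n$. On these time scales the distribution has not yet moved. The kinetic scale $t\sim n$ has recently been reached for two simplified models of a tagged particle. Duerinckx and Le Bihan \cite{DLB} take the large-box limit, add a velocity diffusion, drop the screening and truncate the BBGKY hierarchy, in a dimension that grows with the order of truncation. Bodineau and Le Bris \cite{BLB} need no noise, but their background particles do not interact with each other. Both limits are linear and unscreened equations of Landau type. Nonlinear limits are known for Kac-type models of the Landau equation (see \cite{FW} and its references), where the collision kernel is part of the definition of the model. We know of no earlier derivation of \eqref{eq:LB} on the kinetic time scale from particles interacting through a potential, with or without noise.

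Our starting point is an idea of Du and Li \cite{DL}, which is related to the random batch method \cite{JLL}. They renew the collision partners by drawing a random pairing of the particles at each time $t_m=m\Delta t$. A Landau-type operator then appears as the average over one pairing, and the dependence on the pairing is controlled by a coupled pairing that differs in only two pairs. In \cite{DL} the partners perform a prescribed diffusion. We use the pairing for a different purpose. The partners undergo a collision that has no effect on the velocity distribution, and the collision operator has to come from \eqref{eq:newton}.

\begin{system}[Newtonian dynamics with rare random pairings]\label{sys}
Let $N$ be even, $\Delta t=\kappa L$ for a large constant $\kappa$, and $t_m=m\Delta t$ for $m\ge0$.
\begin{enumerate}
\item Draw the initial positions uniformly and the initial velocities from $f_0$, all independently.
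\item At time $t_m$, draw a uniform pairing $\theta$ of $\{1,\dots,N\}$, independent of the past. The two members of each pair exchange their velocities.
\item On $(t_m,t_{m+1})$, all $N$ particles follow \eqref{eq:newton}.
\end{enumerate}
\end{system}

As the particles are identical, we let each label travel with its velocity. The exchange then reads $X_j\leftarrow X_{\theta(j)}$, and every $V_j$ is continuous in time. An exchange preserves the set of positions, the set of velocities, and hence the force field, the momentum and the energy. Gibbs measures remain invariant. Random velocity exchanges are a familiar conservative perturbation of Hamiltonian dynamics in the theory of hydrodynamic limits \cite{OVY,FFL}. Here their frequency $1/(\kappa L)$ tends to zero, and a particle of unit speed can cross the box $\kappa$ times between two of them.

We prove that Particle system~\ref{sys} converges to \eqref{eq:LB}. Two difficulties come from the screening. First, a pairing does not reset the density fluctuations, which could therefore build up over many steps. We show that Landau damping contracts them at every step. Second, this damping requires the \emph{empirical} velocity distribution to stay stable for a time of order $n$, while $D_f$ depends on a derivative of $f$. We compare the empirical measure with the smooth solution of a linear equation whose coefficients are read off the particles, and recover the missing derivatives by averaging over the directions of the lattice of wave vectors. These estimates take the place of the relative entropy used in \cite{DL}.

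We do not prove the conjecture for the purely deterministic system \eqref{eq:newton}. The pairings are rare on the time scale of the dynamics, but there are about $n/\Delta t$ of them per unit of kinetic time, and the proof needs them.

Section~\ref{sec:formal} explains how the Lenard--Balescu operator arises and defines the effective coefficients. Section~\ref{sec:main} states the main results and deduces them from four estimates. Those on the kinetic coefficients are proved in Section~\ref{sec:coeff}, and the one on the particles in Section~\ref{sec:particles}. Section~\ref{sec:rest} contains the remaining proofs, and Section~\ref{sec:concl} concludes.

\section{A formal derivation of the screened collision operator}\label{sec:formal}

The approximations in this section serve only as motivation and are justified in Sections~\ref{sec:coeff} and~\ref{sec:particles}. The definitions and the exact identities are used throughout.

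\subsection{The linear response between two pairings}

Write $\nu(\varphi)=\int\varphi\,d\nu$ and $\hat\nu(\xi)=\nu(e^{-i\xi\cdot v})$. Put
\[
P=N^{1/1000},\qquad \Lambda=\tfrac{2\pi}{L}\Z^3\setminus\{0\},\qquad \cK=\{k\in\Lambda:|k|\le P\}.
\]
Let $(x_j,v_j)_{j\le N}$ be the state just before a pairing $\theta$, and take that instant as the origin of time. The force field is
\begin{equation}\label{eq:field}
E(t,x)=-\sum_{k\in\Lambda}ik\,\hW(k)\rho_k(t)e^{ik\cdot x},\qquad
\rho_k(t)=\frac1N\sum_je^{-ik\cdot X_j(t)}.
\end{equation}
The following quantities do not depend on $\theta$:
\[
\mu=\frac1N\sum_j\delta_{v_j},\qquad \rho_k^0=\frac1N\sum_je^{-ik\cdot x_j},\qquad \eta_k=N|\rho_k^0|^2-1 .
\]
We compare the motion with the free flights $Y_j(t)=x_{\theta(j)}+tv_j$, whose density modes are $z_k(t)=N^{-1}\sum_je^{-ik\cdot Y_j(t)}$.

Fix $k\in\cK$. We regard functions of $t\in[0,\Delta t]$ also as functions of
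\[
\sigma=|k|t\in[0,S],\qquad S=|k|\Delta t\ge2\pi\kappa,
\]
and we write $(F*F')(\sigma)=\int_0^\sigma F(\sigma-s)F'(s)\,ds$ and $F^\sharp(u)=\int_0^SF(\sigma)e^{iu\sigma}d\sigma$. Omitting the index $k$, define
\begin{equation}\label{eq:res}
\begin{gathered}
\chi(\sigma)=\hat\mu(\sigma e),\qquad K(\sigma)=\hW(k)\,\sigma\chi(\sigma),\\
R+K+K*R=0,\qquad \cR=\delta_0+R,\qquad G=\cR*\chi .
\end{gathered}
\end{equation}
The Volterra equation has a unique continuous solution $R$ for every probability measure $\mu$. Linearizing \eqref{eq:newton} around the free flights gives $\rho_k+K*\rho_k\approx z_k$, that is,
\begin{equation}\label{eq:rhotilde}
\rho_k\approx\tilde\rho_k:=\cR*z_k .
\end{equation}
This is the classical description of fluctuations around the Vlasov dynamics \cite{Klim,BH,Lanc}. In our system the source $z_k$ is random only through the pairing, and
\[
\E z_k(\sigma)\approx\rho_k^0\chi(\sigma),\qquad
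N\,\E\big[z_k(\sigma)\overline{z_k(\sigma')}\big]\approx\chi(\sigma-\sigma')+\eta_k\chi(\sigma)\overline{\chi(\sigma')} .
\]
The first relation shows that one step multiplies the inherited fluctuation $\rho_k^0$ by $G(S)$, which is small when Landau damping holds. The second is the covariance of independent uniform positions, plus a transient that remembers $\rho^0_k$.

\subsection{The effective coefficients and their limit}

One step lasts $\Delta\tau=\Delta t/n$ in kinetic time. To second order in the field, the mean increment of $\mu(\varphi)$ during the step is $\Delta\tau\,\mu(\cL\varphi)$, where
\begin{equation}\label{eq:Ab}
\begin{gathered}
\cL\varphi=\nabla\cdot(A\nabla\varphi)+b\cdot\nabla\varphi,\\
A(v)=\frac1{L^3}\sum_{k\in\cK}|k|\hW(k)^2\alpha_k(e\cdot v)\,e\otimes e,\qquad
b(v)=\frac1{L^3}\sum_{k\in\cK}|k|\hW(k)\beta_k(e\cdot v)\,e .
\end{gathered}
\end{equation}
With $\chi_{v_*}(\sigma)=e^{-i\sigma e\cdot v_*}$, the profiles are
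\begin{equation}\label{eq:alphabeta}
\begin{aligned}
\alpha_k&=\frac1{2S}\int\big|(\cR*\chi_{v_*})^\sharp\big|^2\mu(dv_*)+\frac{\eta_k}{2S}|G^\sharp|^2,\\
\beta_k&=\im\Big(\big(1-\tfrac\sigma S\big)R\Big)^\sharp+\frac{\eta_k}{S}\im G^\sharp .
\end{aligned}
\end{equation}
The computation is in Appendix~\ref{app}. Since $\eta_k\ge-1$ and $G=\int\cR*\chi_{v_*}\,\mu(dv_*)$, Jensen's inequality gives $\alpha_k\ge0$. Thus $A$ is nonnegative.

Expanding the square, the first term of $\alpha_k(u)$ equals $\int a(x)e^{iux}dx$, where
\begin{equation}\label{eq:a}
a(x)=\frac12\iint\Theta(s,s',x)\,\chi(x-s+s')\,\cR(ds)\,\overline{\cR}(ds')
\end{equation}
and $\Theta=S^{-1}|\{\sigma'\in[s',S]:\sigma'+x\in[s,S]\}|$. The factor $\Theta$ vanishes unless $s,s',|x|$ and $|x-s+s'|$ are all at most $S$, and
\begin{equation}\label{eq:Theta}
0\le\Theta\le1,\qquad 1-\Theta\le(s+s'+|x|)/S .
\end{equation}

For a smooth stable density $f$ in place of $\mu$, denote the functions in \eqref{eq:res} by $\chi^f,K^f,R^f,G^f$. Then $1+\int_0^\infty R^fe^{iu\sigma}d\sigma=1/D_f(k,u)$. Let $p_e$ be the density of $e\cdot v$ under $f$. As $S\to\infty$, the profiles tend to
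\begin{equation}\label{eq:limitprofiles}
\alpha_k^f(u)=\frac{\pi p_e(u)}{|D_f(k,u)|^2},\qquad
\beta_k^f(u)=\im\frac1{D_f(k,u)}=\frac{\pi\hW(k)p_e'(u)}{|D_f(k,u)|^2}.
\end{equation}
Define $A^f,b^f,\cL^f$ by \eqref{eq:Ab} with these profiles, and with $\int_{\R^3}dk/(2\pi)^3$ in place of $L^{-3}\sum_{k\in\cK}$. Because $\delta(k\cdot w)=\delta(e\cdot w)/|k|$, equation \eqref{eq:LB} is exactly
\begin{equation}\label{eq:LBFP}
\partial_\tau f=(\cL^f)^*f=\nabla\cdot(A^f\nabla f-b^ff).
\end{equation}

\section{Approximation error and propagation of chaos}\label{sec:main}

\subsection{Assumptions, main results and discussions}

Let $\jp v=(1+|v|^2)^{1/2}$ and $\|h\|_{H^s_\ell}=\|\jp v^\ell h\|_{H^s(\R^3)}$. The norm of $H^s_\ul$ is the supremum of the $H^s(Q)$ norms over unit cubes $Q$. The bounded Lipschitz norm $\|\nu\|_\BL$ is the supremum of $|\nu(\varphi)|$ over $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\le1$.

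\begin{assumption}\label{ass:W}
The potential $W$ is a real radial Schwartz function on $\R^3$.
\end{assumption}

\begin{assumption}\label{ass:f}
The probability densities $f(\tau)$, $0\le\tau\le T$, solve \eqref{eq:LB} with $f(0)=f_0$. They are bounded in $H^{12}_3$ and satisfy the Penrose condition
\begin{equation}\label{eq:penrose}
\inf\big\{|D_{f(\tau)}(k,\zeta)|:\ 0\le\tau\le T,\ k\ne0,\ \im\zeta\ge0\big\}>0 .
\end{equation}
\end{assumption}

For $\hW\ge0$, such solutions are supplied by \cite{DW}. Let $M$ be a centered Maxwellian. By \cite[Theorem~1]{DW}, if $f_0\ge0$ has the mass, momentum and energy of $M$, and $(f_0-M)/\sqrt M$ is small in $H^{12}$, then the solution is global and this quantity stays small. Maxwellians satisfy \eqref{eq:penrose} \cite{Penrose}, so every $T$ is allowed. By \cite[Theorem~3]{DW}, every Schwartz probability density satisfying \eqref{eq:penrose} gives such a solution for some $T>0$. These facts are not used in the proofs.

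Let $\mu^N(\tau)=N^{-1}\sum_j\delta_{V_j(n\tau)}$ be the empirical velocity distribution in kinetic time.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:W} and~\ref{ass:f}, there is $\kappa_0=\kappa_0(W,f)$ with the following property. For every $\kappa\ge\kappa_0$ there is $C=C(W,f,T,\kappa)$ such that, for all even $N$ and all $1\le L\le N^{1/1000}$, Particle system~\ref{sys} satisfies
\begin{equation}
\P\Big(\sup_{0\le\tau\le T}\|\mu^N(\tau)-f(\tau)\|_\BL>C\,\frac{(\log N)^2}{L}\Big)\le CN^{-1/4}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:tag}
In the same setting, draw $V_1(0)$ instead from a probability density $F_0\in H^7_2$ with $F_0\le C_Ff_0$ for some constant $C_F$. Let $F$ solve the linear equation
\begin{equation}\label{eq:tag}
\partial_\tau F=\nabla\cdot(A^f\nabla F-b^fF),\qquad F(0)=F_0 .
\end{equation}
Then, for all $\varphi\in C_c^\infty(\R^3)$ and $0\le\tau\le T$,
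\[
\Big|\E\,\varphi(V_1(n\tau))-\int\varphi\,F(\tau)\,dv\Big|\le C\,C_F\,\frac{(\log N)^2}{L}\,\|\varphi\|_{H^7_2}.
\]
\end{theorem}

If $\hW\ge0$ and $f_0=M\propto e^{-\beta|v|^2/2}$, then $f\equiv M$ and \eqref{eq:tag} reads $\partial_\tau F=\nabla\cdot(A^M(\nabla F+\beta vF))$. This is the large-box form of the screened thermalization equation whose derivation is the aim of \cite{DSR,DLB}. We have not tried to optimize the exponent $1/1000$.

\subsection*{A comment on molecular chaos}

The velocities in Theorem~\ref{thm:main} are exchangeable. Hence, if $L/(\log N)^2\to\infty$, the law of $(V_1,\dots,V_j)(n\tau)$ converges weakly to $f(\tau)^{\otimes j}$ for each fixed $j$ \cite[Proposition~2.2]{Sznitman}. The pairings do not impose this independence, since they never alter the velocities $V_j$ or the set of occupied positions. That the positions remain nearly uniform is also a conclusion of the proof, and it depends on \eqref{eq:penrose}.

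\subsection{Proof of the main results}

From now on $C$ may depend on $W,f,T,\kappa$, but not on $N$ or $L$. Put
\[
\e=N^{-1/2}\log N,\qquad \delta=(\log N)^2/L .
\]
The theorems are trivial unless $\delta$ is small, so we assume that it is. Then $L$, and with it $P\ge L$ and $N$, is large.

We measure the distance between velocity distributions at the frequencies that the particles can feel during one step. Define a measure $\fm$ on $\R^3$ and a seminorm by
\begin{equation}\label{eq:norm}
\begin{gathered}
\int\Phi\,d\fm=\frac1{L^3}\sum_{k\in\cK}\jp k^{-4}\int_{-S}^{S}\jp\sigma^2\Phi(\sigma e)\,d\sigma,\\
\tn\nu=\sup_{|\xi|\le2P\Delta t}\jp\xi^3|\hat\nu(\xi)|+\Big(\int\jp\xi^{14}|\hat\nu|^2\,d\fm\Big)^{1/2}.
\end{gathered}
\end{equation}
The next two statements are proved in Section~\ref{sec:coeff}.

\begin{lemma}\label{lem:norm}
One has $\tn h\le C\|h\|_{H^7_2}$ and $\tn\nu\le CP^{19}\|\nu\|_\BL$.
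\end{lemma}

\begin{proposition}\label{pro:coeff}
The coefficients $A^f,b^f$ are bounded in $W^{8,\infty}$, uniformly on $[0,T]$. There are $\kappa_0,C_1,c_*>0$, depending only on $W$ and $f$, such that the following holds. Let $\kappa\ge\kappa_0$, $\tau\in[0,T]$, and let $\mu$ be a probability measure with $d:=\tn{\mu-f(\tau)}\le2c_*$.
\begin{enumerate}[(i)]
\item For $k\in\cK$ one has $\|R\|_{L^1(0,S)}\le C_1$ and $|G(S)|\le\frac12$. For $k\in\Lambda$ with $|k|\le2P$ one has $|\hat\mu(k\Delta t)|\le\frac12$.
\item Put $C_0=2C_1+4$. If $|\eta_k|\le(C_0\log N)^2$ on $\cK$, then
\[
(A,b)=(A^{f(\tau)},b^{f(\tau)})+(A',b')+(A'',b''),
\]
where $\|(A',b')\|_{H^8_\ul}\le C(d+\delta)$ and $|\partial^\gamma(A'',b'')(v)|\le C\min(1,\delta\jp v)$ for $|\gamma|\le8$.
\end{enumerate}
\end{proposition}

\begin{definition}
A state $(x_j,v_j)_{j\le N}$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $|\rho_k^0|\le C_0\e$ for $k\in\cK$, and $|\rho^0_k|\le P^7\e$ for $k\in\Lambda$ with $P<|k|\le2P$;
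\item[(A2)] $|N^{-1}\sum_je^{-ik\cdot(x_j-sv_j)}|\le P^7\e$ for $k\in\cK$ and $0\le s\le\Delta t$;
\item[(A3)] $N^{-1}\sum_j|v_j|\le N^2$.
\end{itemize}
\end{definition}

The following local estimate is proved in Section~\ref{sec:particles}. Its only randomness is one pairing. The weights are needed only for the tagged particle.

\begin{proposition}\label{pro:step}
Start one step from an admissible state with $\tn{\mu-f(\tau)}\le c_*$ for some $\tau\in[0,T]$. Given $w_j\in[0,1]$, put $\nu_t=N^{-1}\sum_jw_j\delta_{V_j(t)}$ and $I=\nu_{\Delta t}-\nu_0$.
\begin{enumerate}[(i)]
\item With probability at least $1-CN^{-10}$, the state at time $\Delta t$ satisfies \textup{(A1)} and \textup{(A2)}, and $|V_j(t)-v_j|\le CP^4\e$ for all $j$ and all $t\le\Delta t$.
\item One has $\|\E I-\Delta\tau\,\cL^*\nu_0\|_{H^{-5}}\le CP^{19}\e^3$ and $\E\|I\|_{H^{-5}}^2\le CP^{12}\e^4$.
\end{enumerate}
\end{proposition}

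The last ingredient, proved in Section~\ref{sec:linear}, requires no ellipticity.

\begin{lemma}\label{lem:linear}
Let $\ell\in\{0,2\}$. Let $A,b,c$ be measurable in $\tau\in[0,T]$, with $A$ symmetric and nonnegative and $\|(A,b)\|_{H^8_\ul}+\|c\|_{H^7_\ul}\le M_0$. For $h(0)\in H^7_\ell$ and $\Sigma\in L^1(0,T;H^7_\ell)$, the equation
\[
\partial_\tau h=\nabla\cdot(A\nabla h)+b\cdot\nabla h+ch+\Sigma
\]
has a unique solution in $L^\infty(0,T;H^7_\ell)$, and
\[
\|h(\tau)\|_{H^7_\ell}\le C(M_0,T)\Big(\|h(0)\|_{H^7_\ell}+\int_0^\tau\|\Sigma\|_{H^7_\ell}\Big).
\]
For $\ell=2$, the equation $\partial_\tau h=\nabla\cdot(A\nabla h-bh)$ preserves probability densities.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: The good event.}
Let $\tau_m=m\Delta\tau$. Since $\Delta\tau=\kappa L^4/N$, at most $CN$ indices satisfy $\tau_m\le T$, and we consider only these. Call $m$ \emph{regular} if the state just before the pairing at $t_m$ is admissible and $\tn{\mu^N(\tau_m)-f(\tau_m)}\le c_*$. This event belongs to the $\sigma$-field $\mathcal F_m$ generated by the initial data and the earlier pairings. Put $I_m=\mu^N(\tau_{m+1})-\mu^N(\tau_m)$ and
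\[
\mathcal M_m=\sum_{j<m}\mathbf 1_{\{j\text{ regular}\}}\big(I_j-\E[I_j\,|\,\mathcal F_j]\big).
\]
This is a martingale in $H^{-5}$. Doob's inequality and Proposition~\ref{pro:step}(ii) give
\[
\E\max_m\|\mathcal M_m\|_{H^{-5}}^2\le CNP^{12}\e^4\le CN^{-3/4}.
\]
Let $\Omega$ be the event on which:
\begin{itemize}
\item $\max_m\|\mathcal M_m\|_{H^{-5}}\le N^{-1/4}$;
\item the conclusion of Proposition~\ref{pro:step}(i) holds at every regular index;
\item the initial state satisfies (A1) and (A2), its mean speed is at most $N$, and $\|\mu^N(0)-f_0\|_{H^{-5}}\le N^{-1/4}$.
\end{itemize}
The last two initial conditions fail with probability $O(N^{-1/2})$ by Markov's inequality, since $\int|v|f_0<\infty$ and $\E\|\mu^N(0)-f_0\|^2_{H^{-5}}\le C/N$. Given velocities of mean speed at most $N$, Hoeffding's inequality and a union bound over $k$ and over a grid of mesh $N^{-2}$ in $s$ give (A1) and (A2) with probability $1-O(N^{-10})$. Therefore $\P(\Omega^c)\le CN^{-1/4}$. Also $|E|\le CL^3$ always, so each velocity changes by at most $CN$ up to time $nT$. Hence (A3) holds throughout on $\Omega$.

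We work on $\Omega$ and prove by induction that all indices are regular. Suppose that every $j<m$ is regular, and put $\tau'=\min(\tau_m,T)$. The case $m=0$ is included. The constants below do not depend on $m$.

\textbf{Step 2: A linear equation for the empirical measure.}
For $\tau\in[\tau_j,\tau_{j+1})$, $j<m$, let $\cL_\tau$ be the operator \eqref{eq:Ab} of the state at $t_j$, with coefficients $A_j,b_j$. By Proposition~\ref{pro:coeff} these are bounded in $H^8_\ul$ by a constant. We claim that, for $\tau\le\tau'$,
\begin{equation}\label{eq:approx}
\mu^N(\tau)=\mu^N(0)+\int_0^\tau\cL_s^*\mu^N(s)\,ds+\cE(\tau),\qquad \|\cE(\tau)\|_{H^{-5}}\le CN^{-1/4}.
\end{equation}
Indeed, sum the increments $I_j$. The martingale contributes at most $N^{-1/4}$, and the errors in the conditional means add up to $CNP^{19}\e^3$. Within one step the velocities move by at most $CP^4\e$, and both $\varphi$ and $\cL_s\varphi$ have Lipschitz constant at most $C\|\varphi\|_{H^5}$. So the last incomplete step, and the replacement of $\mu^N(\tau_j)$ by $\mu^N(s)$ in the integral, cost $C(P^4\e+\Delta\tau)$. All these terms are $O(N^{-1/4})$.

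\textbf{Step 3: Comparison with a smooth random density.}
Let $g$ solve $\partial_\tau g=\cL_\tau^*g$ on $[0,\tau']$, with $g(0)=f_0$. By Lemma~\ref{lem:linear}, $g$ is a probability density and $\|g\|_{H^7_2}\le C$. Given $\tau\le\tau'$ and $\varphi\in H^7$, solve $\partial_s\varphi_s+\cL_s\varphi_s=0$ backwards from $\varphi_\tau=\varphi$. The same lemma gives $\|\varphi_s\|_{H^7}+\|\partial_s\varphi_s\|_{H^5}\le C\|\varphi\|_{H^7}$. The map $s\mapsto\mu^N(s)-\cE(s)$ is Lipschitz in $H^{-5}$. Differentiating its pairing with $\varphi_s$, we obtain
\begin{equation}\label{eq:dual}
(\mu^N-g)(\tau)(\varphi)=(\mu^N(0)-f_0)(\varphi_0)+\cE(\tau)(\varphi)-\int_0^\tau\cE(s)(\partial_s\varphi_s)\,ds .
\end{equation}
This identity holds path by path, so it does not matter that $\varphi_s$ depends on the future. It yields $\|\mu^N-g\|_{H^{-7}}\le CN^{-1/4}$.

Next let $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\le1$ and $r\in(0,1)$. Let $\varphi^r$ be a mollification of $\varphi$ at scale $r$, and let $\phi$ be a standard cutoff at radius $r^{-2}$. Then
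\[
|\varphi-\varphi^r|\le Cr,\qquad \|\phi\varphi^r\|_{H^7}+\|\phi\|_{H^7}\le Cr^{-9},\qquad g(1-\phi)\le Cr\|g\|_{H^0_2}.
\]
Since both measures have mass one, $\mu^N(1-\phi)=g(1-\phi)-(\mu^N-g)(\phi)$. Therefore $\|\mu^N-g\|_\BL\le C(r+r^{-9}N^{-1/4})$. Choose $r=N^{-1/40}=P^{-25}$. With Lemma~\ref{lem:norm}, this gives
\begin{equation}\label{eq:mug}
\|\mu^N-g\|_\BL+\tn{\mu^N-g}\le CP^{-6}\le C\delta\qquad\text{on }[0,\tau'].
\end{equation}

\textbf{Step 4: Comparison with the kinetic solution.}
The difference $h=g-f$ solves $\partial_\tau h=\cL_\tau^*h+\Sigma$ with $h(0)=0$, where
\[
\Sigma=\nabla\cdot\big((A_j-A^f)\nabla f-(b_j-b^f)f\big)\qquad\text{on }[\tau_j,\tau_{j+1}).
\]
Equation \eqref{eq:LBFP} gives $\|\partial_\tau f\|_{H^7_2}\le C$, so $\tn{f(\tau)-f(\tau_j)}\le C\Delta\tau$ on this interval. By the regularity of $j$, \eqref{eq:mug} and Lemma~\ref{lem:norm},
\[
\tn{\mu^N(\tau_j)-f(\tau)}\le\min\big(2c_*,\ C\delta+C\|h(\tau_j)\|_{H^7_2}\big).
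\]
Functions in $H^8_\ul$ are multipliers of $H^8$, and $f$ is bounded in $H^9_3$. Proposition~\ref{pro:coeff}(ii) therefore gives
\[
\|\Sigma(\tau)\|_{H^7_2}\le C\delta+C\sup_{s\le\tau}\|h(s)\|_{H^7_2}.
\]
By Lemma~\ref{lem:linear} and Gr\"onwall's inequality, $\|h\|_{H^7_2}\le C\delta$. Together with \eqref{eq:mug},
\begin{equation}\label{eq:final}
\|\mu^N-f\|_\BL+\tn{\mu^N-f}\le C\delta\qquad\text{on }[0,\tau'].
\end{equation}
We may assume $C\delta\le c_*$. If $\tau_m\le T$, the state at $t_m$ is admissible by the definition of $\Omega$, so $m$ is regular. The induction continues until $\tau'=T$, and \eqref{eq:final} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tag}]
Let $w=F_0/(C_Ff_0)$, with $w=0$ where $f_0=0$. In the untagged system put $\nu(\tau)=N^{-1}\sum_jw(V_j(0))\delta_{V_j(n\tau)}$. By a change of measure and exchangeability, the expectation in the theorem equals $C_F\,\E\,\nu(\tau)(\varphi)$.

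Apply Steps 1 and 2 also with the weights $w_j=w(V_j(0))$. Outside an event of probability $CN^{-1/4}$, estimate \eqref{eq:final} holds on $[0,T]$, and $\nu$ satisfies \eqref{eq:approx} with the same operators $\cL_s$. Let $\varphi_s$ solve the deterministic equation $\partial_s\varphi_s+\cL^{f(s)}\varphi_s=0$, $\varphi_\tau=\varphi$. By Lemma~\ref{lem:linear} with $\ell=2$, Proposition~\ref{pro:coeff}(ii) and \eqref{eq:final},
\[
\|(\cL_s-\cL^{f(s)})\varphi_s\|_\infty\le C\delta\|\varphi\|_{H^7_2}.
\]
The computation leading to \eqref{eq:dual} then gives $|\nu(\tau)(\varphi)-\nu(0)(\varphi_0)|\le C\delta\|\varphi\|_{H^7_2}$. On the exceptional event this difference is at most $C\|\varphi\|_{H^7_2}$. Finally, $C_F\,\E\,\nu(0)(\varphi_0)=\int\varphi_0F_0=\int\varphi F(\tau)$.
\end{proof}

\section{The coefficients of the kinetic equation}\label{sec:coeff}

\subsection{Averaging over the lattice directions}

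For a single direction $e$, the profiles \eqref{eq:alphabeta} involve one derivative of $\mu$, and the divergence in \eqref{eq:LBFP} costs another. In three dimensions, the Radon transform and its adjoint each gain one derivative after averaging over $e$. Duerinckx and Winter \cite{DW} use Radon transforms to prevent this loss for \eqref{eq:LB}. We need such a gain for the finite set $\cK$, uniformly in $L$. This is where $\Delta t=O(L)$ is essential.

\begin{lemma}\label{lem:planch}
Every unit cube $Q$ satisfies $\fm(Q)\le C$. Consequently,
\begin{equation}\label{eq:planch}
\int|\Phi|^2d\fm\le C\|\Phi\|_{H^2(\R^3)}^2,
\end{equation}
and, for any functions $q_k\in L^2(-S,S)$,
\begin{equation}\label{eq:back}
\Big\|\frac1{L^3}\sum_{k\in\cK}\jp k^{-4}\int_{-S}^Sq_k(\sigma)e^{i\sigma e\cdot v}d\sigma\Big\|_{H^8_\ul}^2
\le\frac C{L^3}\sum_{k\in\cK}\jp k^{-4}\|\jp\sigma^7q_k\|_{L^2}^2 .
\end{equation}
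\end{lemma}

\begin{proof}
Let $\xi_0$ be the center of $Q$ and $\Xi=|\xi_0|$. If $\Xi\le2$, use $L^{-3}\sum_{k\in\Lambda}\jp k^{-4}\le C$. Suppose $\Xi>2$. If the segment $\{\sigma e:|\sigma|\le S\}$ meets $Q$, then $S\ge\Xi/2$, and the distance from $k$ to the line $\R\xi_0$ is at most $|k|/\Xi$.

Consider such $k$ with $r\le|k|<2r$, where $r\in2^{\Z}$. They lie in a cylinder of length $4r$ and radius $2r/\Xi$. If there is any such $k$, then $2r\kappa L\ge\Xi/2$, so the radius is at least $1/(2\kappa L)$. All dimensions of the cylinder thus exceed a constant times the lattice spacing, and it contains at most $CL^3r^3/\Xi^2$ points of $\Lambda$. Each of them contributes at most $CL^{-3}\jp r^{-4}\Xi^2$. Hence $\fm(Q)\le C\sum_rr^3\jp r^{-4}\le C$.

Summing $\sup_Q|\Phi|^2\le C\|\Phi\|^2_{H^2(Q)}$ over a tiling gives \eqref{eq:planch}. For \eqref{eq:back}, test a derivative of order at most $8$ against $\phi\in L^2$ supported in a unit cube. By the Cauchy--Schwarz inequality, the square of the result is at most the right-hand side of \eqref{eq:back} times $\int|\hat\phi|^2d\fm$. Translating $\phi$ does not change $|\hat\phi|$, so we may center its cube at the origin. Then \eqref{eq:planch} gives $\int|\hat\phi|^2d\fm\le C\|\phi\|^2_{L^2}$.
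\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
Since $\jp v^{-2}\in L^2$, we have $\jp\xi^7|\hat h|\le C\|h\|_{W^{7,1}}\le C\|h\|_{H^7_2}$. Also $\|\jp\xi^7\hat h\|_{H^2}\le C\|h\|_{H^7_2}$, and \eqref{eq:planch} gives the first claim. For the second, $|\hat\nu(\xi)|\le C\jp\xi\|\nu\|_\BL$. Only frequencies $|\xi|\le CP^2$ occur in \eqref{eq:norm}, so $\fm(\R^3)\le CP^6$ and $\tn\nu\le C(P^8+P^{16}P^3)\|\nu\|_\BL$.
\end{proof}

\subsection{Stability and consistency of the effective coefficients}

\begin{proof}[Proof of Proposition~\ref{pro:coeff}]
Write $f=f(\tau)$. All bounds are uniform in $\tau$ and $k$. In Steps 1 and 2 the constants do not depend on $\kappa$.

\textbf{Step 1: The resolvent of $f$.}
Assumption~\ref{ass:f} implies
\begin{equation}\label{eq:fhat}
|\hat f(\xi)|+|\nabla\hat f(\xi)|\le C\jp\xi^{-12}.
\end{equation}
Thus $\|\jp\sigma^{10}K^f\|_{L^2}\le C$. The Fourier--Laplace transform of $K^f$ is $D_f-1$. It lies in the Hardy space of the upper half-plane, with boundary values bounded in $H^{10}(\R)$. By \eqref{eq:penrose} and the chain rule, the same is true of $1/D_f-1$. By the Paley--Wiener theorem, $1/D_f-1$ is the transform of a function on $(0,\infty)$. That function solves the Volterra equation in \eqref{eq:res}, so it is $R^f$. Hence
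\begin{equation}\label{eq:Rf}
\|\jp\sigma^{10}R^f\|_{L^2(0,\infty)}+\|\jp\sigma^9R^f\|_{L^1(0,\infty)}\le C,\qquad |G^f(\sigma)|\le C\jp\sigma^{-9}.
\end{equation}
Choose $\kappa_0$ so that $|G^f(\sigma)|\le\frac14$ and $|\chi^f(\sigma)|\le\frac14$ for $\sigma\ge2\pi\kappa_0$.

\textbf{Step 2: The resolvent of $\mu$.}
In Steps 2 and 3 all functions are cut off outside $[-S,S]$. Put $[F]=\|\jp\sigma^7F\|_{L^2}$. For convolutions on the line or on the half-line, Young's inequality gives
\begin{equation}\label{eq:tame}
\|F\|_1\le C[F],\qquad [F*F']\le C\big([F]\,\|F'\|_1+\|F\|_1[F']\big).
\end{equation}
Let $d_k=\|\jp\sigma^8(\chi-\chi^f)\|_{L^2}$. By \eqref{eq:norm},
\begin{equation}\label{eq:dk}
|\chi-\chi^f|\le d\,\jp\sigma^{-3},\qquad L^{-3}\sum_{k\in\cK}\jp k^{-4}d_k^2\le d^2 .
\end{equation}
So $H=(K-K^f)*\cR^f$ satisfies $\|H\|_1\le Cd$ and $[H]\le Cd_k$. The resolvent identity reads
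\[
R-R^f=-\cR^f*H-(R-R^f)*H .
\]
If $c_*$ is small, the last term can be absorbed, first in $L^1$ and then in $[\,\cdot\,]$ by \eqref{eq:tame}. We get
\begin{equation}\label{eq:dR}
\|R-R^f\|_1\le Cd,\qquad [R-R^f]\le Cd_k .
\end{equation}
Since $G-G^f=\cR*(\chi-\chi^f)+(R-R^f)*\chi^f$, it follows that
\begin{equation}\label{eq:dG}
\|G-G^f\|_\infty\le Cd,\qquad \|G\|_1\le C,\qquad [G]\le C(1+d_k).
\end{equation}
As $|k|\Delta t\ge2\pi\kappa_0$ for all $k\in\Lambda$, assertion (i) follows after decreasing $c_*$.

\textbf{Step 3: Dependence on the state.}
Let $\alpha_k^\circ,\beta^\circ_k,a^\circ,A^\circ,b^\circ$ be given by \eqref{eq:Ab}--\eqref{eq:a} with $f$ in place of $\mu$ and with $\eta_k=0$. Set $(A',b')=(A,b)-(A^\circ,b^\circ)$.

Telescope $a-a^\circ$ into three terms. Since $0\le\Theta\le1$, each is dominated pointwise by a convolution of three factors. One factor is $|\chi-\chi^f|$ or $|R-R^f|$, possibly reflected. It has $[\,\cdot\,]\le Cd_k$ and $\|\cdot\|_1\le C\min(1,d_k)$. Apart from Dirac masses at the origin, the other two have $\|\cdot\|_1\le C$ and $[\,\cdot\,]\le C(1+d_k)$. Hence \eqref{eq:tame} gives $[a-a^\circ]\le Cd_k$. The first term of $\beta_k$ is handled by \eqref{eq:dR}.

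Next, $|G^\sharp|^2$ is the transform of the autocorrelation of $G\mathbf 1_{[0,S]}$. This autocorrelation is supported in $[-S,S]$ and has $[\,\cdot\,]\le C(1+d_k)$ by \eqref{eq:dG}. Moreover $|k||\eta_k|/S=|\eta_k|/\Delta t\le C\delta$. As $\hW$ decays rapidly, every entry of $A'$ and $b'$ has the form in \eqref{eq:back}, with $[q_k]\le C(d_k+\delta)$. By \eqref{eq:dk}, $\|(A',b')\|_{H^8_\ul}\le C(d+\delta)$.

\textbf{Step 4: Consistency.}
It remains to estimate $(A'',b'')=(A^\circ,b^\circ)-(A^f,b^f)$. Replacing $\Theta$ and $(1-\sigma/S)_+$ by $1$ turns $\alpha_k^\circ,\beta_k^\circ$ into $\alpha^f_k,\beta^f_k$. By \eqref{eq:Theta}, \eqref{eq:fhat} and \eqref{eq:Rf},
\[
\|\alpha_k^\circ-\alpha_k^f\|_{W^{8,\infty}(\R)}+\|\beta_k^\circ-\beta_k^f\|_{W^{8,\infty}(\R)}\le C/S .
\]
Since $|k|/S=1/(\kappa L)$, this replacement changes the coefficients by $O(1/L)$ in $W^{8,\infty}$.

By \eqref{eq:fhat}, the functions $p_e(u)$ and $\int_0^\infty\sigma e^{iu\sigma}\hat f(\sigma e)d\sigma$ have bounded derivatives $\partial_u^j$ for $j\le9$ and $\nabla_e\partial_u^j$ for $j\le8$. Let $\Phi(k,v)$ be a $v$-derivative of order at most $8$ of the integrand defining $A^f$ or $b^f$. The factor $|k|$ in this integrand compensates $|\nabla_ke|\le C/|k|$. With \eqref{eq:penrose} and \eqref{eq:limitprofiles}, we find
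\[
|\Phi|\le C|k|\jp k^{-6},\qquad |\nabla_k\Phi|\le C\jp v\jp k^{-4}.
\]
The first bound shows that the integrals and the lattice sums are bounded in $W^{8,\infty}$, and that the terms with $|k|>P$ contribute $O(1/L)$. The second shows that the lattice sum differs from the integral by at most $C\jp v/L$. This completes the proof.
\end{proof}

\section{Estimates for the particle system}\label{sec:particles}

This section proves Proposition~\ref{pro:step}. We keep its hypotheses and the notation of Section~\ref{sec:formal}, and write $\nu=\nu_0$.

\subsection{Expansion around the free flights}

The following lemma is proved in Section~\ref{sec:conc}.

\begin{lemma}\label{lem:conc}
With probability at least $1-CN^{-10}$, for all $q\in\Lambda$ with $|q|\le2P$ and all $|\xi|\le N$,
\begin{equation}\label{eq:good}
\Big|\frac1N\sum_jw_je^{-iq\cdot x_{\theta(j)}-i\xi\cdot v_j}-\rho_q^0\,\hat\nu(\xi)\Big|\le\e .
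\end{equation}
\end{lemma}

Call $\theta$ \emph{good} if \eqref{eq:good} holds both for the given weights and for $w_j\equiv1$. Until Section~\ref{sec:local} we fix a good pairing.

For a test function $\psi(v)=\int e^{-i\xi\cdot v}\lambda(d\xi)$, with $\lambda$ a complex measure, put $\|\psi\|_{(p)}=\int\jp\xi^p|\lambda|(d\xi)$. Constants are allowed, and $\|\psi\|_{C^p}\le C\|\psi\|_{(p)}\le C\|\psi\|_{H^{p+2}}$. The left-hand side of \eqref{eq:good} is at most $\e+2|\xi|/N$ for every $\xi\in\R^3$. By superposition, for $0<|q|\le2P$ and $|\xi|\le2P\Delta t$,
\begin{equation}\label{eq:good2}
\Big|\frac1N\sum_jw_je^{-iq\cdot x_{\theta(j)}-i\xi\cdot v_j}\psi(v_j)\Big|\le(|\rho_q^0|+C\e)\|\psi\|_{(1)} .
\end{equation}
Define
\begin{gather*}
m_k^\psi(t)=\frac1N\sum_jw_je^{-ik\cdot X_j(t)}\psi(V_j(t)),\qquad
z_k^\psi(t)=\frac1N\sum_jw_je^{-ik\cdot Y_j(t)}\psi(v_j),\\
\Gamma_k^\psi(t)=\hW(k)\,\nu\big(ik\cdot\nabla_v(e^{-ik\cdot vt}\psi)\big),\qquad
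\fa(t)=\e+\max_{k\in\cK,\ s\le t}|\rho_k(s)| .
\end{gather*}

\begin{lemma}\label{lem:expand}
For $k\in\cK$ and $t\le\Delta t$,
\begin{equation}\label{eq:expand}
\Big|m_k^\psi(t)-z_k^\psi(t)+\int_0^t\Gamma_k^\psi(t-s)\rho_k(s)\,ds\Big|\le CP^{13}\fa(t)^2\|\psi\|_{(2)} .
\end{equation}
\end{lemma}

\begin{proof}
Write $\fa=\fa(t)$ and take $\|\psi\|_{(2)}=1$. As $\hW$ is Schwartz, the modes $|k|>P$ contribute $O(N^{-2})$ to $E$ and $\nabla E$. So $|E|+|\nabla E|\le CP^3\fa$ on $[0,t]$. Since $\Delta t\le CP$,
\begin{equation}\label{eq:displ}
|V_j-v_j|\le CP^4\fa,\qquad |X_j-Y_j|\le CP^5\fa .
\end{equation}
By Taylor's formula and \eqref{eq:newton}, the difference $e^{-ik\cdot X_j(t)}\psi(V_j(t))-e^{-ik\cdot Y_j(t)}\psi(v_j)$ equals
\[
e^{-ik\cdot Y_j(t)}\int_0^tE(s,X_j(s))\cdot\Psi_{t-s}(v_j)\,ds+O(P^{12}\fa^2),\qquad \Psi_s=\nabla\psi-isk\psi .
\]
Here $\|\Psi_s\|_{(1)}\le CP^2$. Replacing $X_j(s)$ by $Y_j(s)$, and dropping the modes outside $\cK$, costs $O(P^{11}\fa^2)$. After averaging over $j$ with the weights $w_j$, the mode $l\in\cK$ of \eqref{eq:field} contributes
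\[
-\hW(l)\int_0^t\rho_l(s)\,il\cdot\frac1N\sum_jw_je^{-i(k-l)\cdot x_{\theta(j)}-i(kt-ls)\cdot v_j}\Psi_{t-s}(v_j)\,ds .
\]
For $l=k$ this is exactly $-\int_0^t\Gamma^\psi_k(t-s)\rho_k(s)ds$. For $l\ne k$, the average over $j$ is $O(P^9\e)$ by \eqref{eq:good2} and (A1). These terms add up to $O(P^{13}\fa\e)$, and $\e\le\fa$.
\end{proof}

\subsection{Propagation of the bounds on the field}

Take $\psi=1$ and $w_j\equiv1$. Then $\Gamma_k^\psi(t)=\hW(k)|k|^2t\,\hat\mu(kt)$, and in the variable $\sigma$ estimate \eqref{eq:expand} reads $|\rho_k+K*\rho_k-z_k|\le CP^{13}\fa^2$. Also $|z_k-\rho_k^0\chi|\le\e$ by \eqref{eq:good}. Convolving with $\cR$ and using Proposition~\ref{pro:coeff}(i), we obtain
\begin{equation}\label{eq:lin}
|\rho_k-\tilde\rho_k|\le CP^{13}\fa^2,\qquad |\tilde\rho_k-\rho_k^0G|\le(1+C_1)\e .
\end{equation}
Since $|G|\le1+C_1$ and $|\rho^0_k|\le C_0\e$, it follows that $\fa(t)\le C\e+CP^{13}\fa(t)^2$. The function $\fa$ is continuous, $\fa(0)\le(1+C_0)\e$, and $P^{13}\e$ is small. Therefore, on the whole interval $[0,\Delta t]$ and for $k\in\cK$,
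\begin{equation}\label{eq:fieldbound}
\fa\le C\e,\qquad |\tilde\rho_k|\le C\e,\qquad |\rho_k-\tilde\rho_k|\le CP^{13}\e^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pro:step}(i)]
The bound on the velocities is \eqref{eq:displ}. For $k\in\cK$, estimate \eqref{eq:lin} and $|G(S)|\le\frac12$ give
\[
|\rho_k(\Delta t)|\le\tfrac12C_0\e+(1+C_1)\e+CP^{13}\e^2\le C_0\e,
\]
because $C_0=2C_1+4$. For $P<|k|\le2P$, estimates \eqref{eq:displ} and \eqref{eq:good} and the bound $|\hat\mu(k\Delta t)|\le\frac12$ give
\[
|\rho_k(\Delta t)|\le|z_k(\Delta t)|+CP^6\e\le\tfrac12P^7\e+CP^6\e\le P^7\e .
\]
This proves (A1). Finally, $X_j(\Delta t)-sV_j(\Delta t)=Y_j(\Delta t-s)+O(P^5\e)$. So the sum in (A2) equals $z_k(\Delta t-s)+O(P^6\e)=O(P^6\e)$ for $k\in\cK$, and (A2) holds.
\end{proof}

\subsection{The local error}\label{sec:local}

\begin{proof}[Proof of Proposition~\ref{pro:step}(ii)]
Let $\varphi$ be real with $\|\varphi\|_{H^5}\le1$, and put $\psi_k=k\cdot\nabla\varphi$, so that $\|\psi_k\|_{(2)}\le C|k|$. Changing $k$ into $-k$ in \eqref{eq:field}, we have
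\[
I(\varphi)=\re\sum_{k\in\cK}i\hW(k)\int_0^{\Delta t}\overline{\rho_k}\,m_k^{\psi_k}\,dt+O(PN^{-2}).
\]
Let $J(\varphi)$ be the same sum with $\rho_k$ replaced by $\tilde\rho_k$, and $m_k^{\psi_k}$ by
\[
\tilde m_k(t)=z_k^{\psi_k}(t)-\int_0^t\Gamma_k^{\psi_k}(t-s)\tilde\rho_k(s)\,ds .
\]
Note that $\int_0^{\Delta t}|\Gamma^{\psi_k}_k|\le CP^2|k|$. For a good pairing, \eqref{eq:good2}, \eqref{eq:expand} and \eqref{eq:fieldbound} give
\[
|\tilde m_k|\le CP^2\e|k|,\qquad |m_k^{\psi_k}-\tilde m_k|\le CP^{15}\e^2|k| .
\]
Since $\Delta t\sum_k|k||\hW(k)|\le CP^4$, we deduce, uniformly in $\varphi$,
\begin{equation}\label{eq:IJ}
|J(\varphi)|\le CP^6\e^2,\qquad |I(\varphi)-J(\varphi)|\le CP^{19}\e^3 .
\end{equation}
For an arbitrary pairing, $|z_k|\le1$ and $|z_k^{\psi_k}|\le C|k|$, so $|I(\varphi)|+|J(\varphi)|\le CP^6$. Pairings that are not good have probability $O(N^{-10})$. This proves the bound on $\E\|I\|^2_{H^{-5}}$, and it gives $|\E I(\varphi)-\E J(\varphi)|\le CP^{19}\e^3$.

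The quantity $J$ is a quadratic form in the free modes, with coefficients that do not depend on $\theta$. Its mean is computed in Appendix~\ref{app}:
\begin{equation}\label{eq:EJ}
\E J(\varphi)=\Delta\tau\,\nu(\cL\varphi)+O(P^{13}\e/N).
\end{equation}
As $1/N\le\e^2$, the proposition follows.
\end{proof}

\section{The remaining proofs}\label{sec:rest}

\subsection{Concentration for a random pairing}\label{sec:conc}

Given a pairing $\theta$, an index $i$, and $j\notin\{i,\theta(i)\}$, replace the pairs $\{i,\theta(i)\}$ and $\{j,\theta(j)\}$ by $\{i,j\}$ and $\{\theta(i),\theta(j)\}$. This switch is the coupled batch of \cite{DL}. Its use in a martingale inequality is standard in the theory of random regular graphs \cite{Wormald}.

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Fix $q$ and $\xi$, and let $Z(\theta)$ be the average over $j$ in \eqref{eq:good}. A switch changes four terms, so it changes $Z$ by at most $8/N$. Reveal the pairs one by one, each time exposing the partner of the smallest unpaired index $i$. For two possible partners of $i$, the switch is a bijection between the corresponding sets of completions. The Doob martingale of $Z$ therefore has $N/2$ increments, each bounded by $8/N$. Azuma's inequality gives
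\[
\P(|Z-\E Z|>\e/2)\le4e^{-cN\e^2}=4e^{-c(\log N)^2}
\]
with an absolute $c>0$. Since $\theta(j)$ is uniform among the indices other than $j$, we have $\E Z=\rho_q^0\hat\nu(\xi)+O(1/N)$. By (A3), the left-hand side of \eqref{eq:good} is $2N^2$-Lipschitz in $\xi$. A union bound over the $O(P^6)$ values of $q$ and over a grid of mesh $N^{-3}$ in $\{|\xi|\le N\}$ finishes the proof.
\end{proof}

\subsection{The degenerate linear equation}\label{sec:linear}

We use Oleinik's inequality \cite[Lemma~3.2.3]{SV}. If $A$ is a nonnegative symmetric $C^2$ matrix field on $\R^3$ and $U$ is a symmetric matrix, then
\begin{equation}\label{eq:oleinik}
|\tr(\partial_iA\,U)|^2\le C\|\nabla^2A\|_\infty\tr(UAU).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
The function $\jp v^2h$ solves an equation of the same form, with the same $A$ and with $CM_0$ in place of $M_0$. So we may take $\ell=0$. Suppose first that the coefficients and the data are smooth and that $A$ is uniformly elliptic. For $|\gamma|\le7$, Leibniz' rule gives
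\[
\partial_\tau\partial^\gamma h=\nabla\cdot(A\nabla\partial^\gamma h)+b\cdot\nabla\partial^\gamma h
+\sum_i\gamma_i\tr\big(\partial_iA\,\nabla^2\partial^{\gamma-1_i}h\big)+r_\gamma+\partial^\gamma\Sigma,
\]
where $1_i$ is the $i$th unit multi-index. The remainder $r_\gamma$ is a sum of products $\nabla^p(A,b)\,\nabla^qh$ with $p\le8$, $q\le7$, $p+q\le9$, and of products $\nabla^pc\,\nabla^qh$ with $p+q\le7$. In each product, either the first factor is bounded by Sobolev embedding, or it lies in $L^2_\ul$ and $q\le2$. In the second case we use $\sum_Q\sup_Q|\nabla^qh|^2\le C\|h\|_{H^4}^2$ over a tiling by unit cubes. Thus $\|r_\gamma\|_{L^2}\le C\|h\|_{H^7}$.

Multiply by $\partial^\gamma h$, integrate, and sum over $\gamma$. The first term yields $-\mathcal D$, where $\mathcal D=\sum_{|\gamma|\le7}\int\nabla\partial^\gamma h\cdot A\nabla\partial^\gamma h$. The second is $O(\|h\|^2_{H^7})$ after an integration by parts. By \eqref{eq:oleinik} with $U=\nabla^2\partial^{\gamma-1_i}h$, the third is at most $C\mathcal D^{1/2}\|h\|_{H^7}$. Hence
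\[
\frac{d}{d\tau}\|h\|_{H^7}^2\le C\|h\|_{H^7}^2+C\|\Sigma\|_{H^7}\|h\|_{H^7},
\]
with $C$ depending only on $M_0$. This gives the stated bound.

In general, mollify the coefficients and the data, add a vanishing multiple of the identity to $A$, and pass to a weak limit. Uniqueness follows from the $L^2$ energy estimate. For the equation in divergence form, the approximations preserve sign and mass. So does the limit, because a bound in $H^7_2$ makes the tails uniformly small in $L^1$.
\end{proof}

\section{Conclusions}\label{sec:concl}

A random pairing at intervals proportional to the crossing time of a large box is enough for mean-field Newtonian particles to follow the Lenard--Balescu equation on its kinetic time scale. The limit is nonlinear and screened, and it holds on every bounded interval on which the kinetic solution is smooth and stable. The pairing carries no information about the collision kernel. The diffusion, the friction and the dielectric function all come from Newton's equations.

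The main remaining question is whether the pairings can be removed. Our argument also leaves open boxes as large as the mean free path, where spatial inhomogeneity matters, and the Coulomb potential, for which the uniform bound \eqref{eq:penrose} fails at small wave numbers.

\appendix

\section{Computation of the mean increment}\label{app}

We prove \eqref{eq:EJ}. Fix $k\in\cK$, and put $p_j=e^{-ik\cdot x_j}$ and $\rho=\rho^0_k$. Let $i\ne j$. With probability $1/(N-1)$ these two indices are partners. Otherwise $(\theta(i),\theta(j))$ is an ordered pair of distinct indices outside $\{i,j\}$, and each such pair has probability $1/((N-1)(N-3))$. Hence
\[
\E\big[p_{\theta(i)}\overline{p_{\theta(j)}}\big]
=\frac{p_j\overline{p_i}}{N-1}+\frac{|N\rho-p_i-p_j|^2-(N-2)}{(N-1)(N-3)}
=\frac{\eta_k+p_j\overline{p_i}}{N}+O\Big(\frac{|\rho|}N+\frac1{N^2}\Big).
\]
For $i=j$ the expectation is $1$. Write $\{F\}=N^{-1}\sum_jF_j$. For $|F_j|,|F_j'|\le1$ we obtain
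\[
N\,\E\big[\{p_\theta F\}\overline{\{p_\theta F'\}}\big]
=\{F\overline{F'}\}+\eta_k\{F\}\overline{\{F'\}}+\{\overline pF\}\{p\overline{F'}\}+O(|\rho|+N^{-1}).
\]
Take $F_j=w_je^{-i\sigma e\cdot v_j}\psi(v_j)$ and $F'_j=e^{-i\sigma'e\cdot v_j}$, with $\sigma,\sigma'\in[0,S]$. Then $\{p\overline{F'}\}$ is the sum in (A2) at $s=\sigma'/|k|$. With $u=e\cdot v$, it follows that
\begin{equation}\label{eq:cov}
N\,\E\big[z_k^\psi(\sigma)\overline{z_k(\sigma')}\big]
=\nu\Big(\psi\,e^{-iu\sigma}\big(e^{iu\sigma'}+\eta_k\overline{\chi(\sigma')}\big)\Big)+O(P^7\e\|\psi\|_\infty).
\end{equation}

Next, insert the definition of $\Gamma_k^{\psi_k}$ into $J$, and use $\re\iint_{s<t}\overline{F(t)}F(s)\,ds\,dt=\frac12|\int F|^2$. In the variable $\sigma$ this gives
\begin{equation}\label{eq:Jexplicit}
J(\varphi)=\sum_{k\in\cK}\Big[-\hW(k)\im\int_0^S\overline{\tilde\rho_k}\,z_k^{e\cdot\nabla\varphi}\,d\sigma
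+\frac{\hW(k)^2}2\,\nu\Big(e\cdot\nabla\big(|\tilde\rho_k^{\,\sharp}(u)|^2\,e\cdot\nabla\varphi\big)\Big)\Big].
\end{equation}
Recall that $\tilde\rho_k=\cR*z_k$ and $\|R\|_1\le C_1$. The error in \eqref{eq:cov} thus contributes to $\E J$ at most
\[
\frac{CP^7\e}{N}\sum_{k\in\cK}|\hW(k)|\,S^3\le\frac{CP^{13}\e}{N}.
\]
The main term of \eqref{eq:cov} contributes to $N\,\E[z_k^\psi(\sigma)\overline{\tilde\rho_k(\sigma)}]$ the quantity
\[
\nu\Big(\psi\Big[1+\int_0^\sigma\overline{R(s)e^{ius}}\,ds+\eta_k\overline{G(\sigma)e^{iu\sigma}}\Big]\Big).
\]
For real $\psi$, minus the imaginary part of its integral over $[0,S]$ is $S\,\nu(\psi\beta_k(u))$. For $\psi=1$ and $w_j\equiv1$, the main term of \eqref{eq:cov} is
\[
\int\chi_{v_*}(\sigma)\overline{\chi_{v_*}(\sigma')}\,\mu(dv_*)+\eta_k\chi(\sigma)\overline{\chi(\sigma')},
\]
so its contribution to $N\,\E|\tilde\rho_k^{\,\sharp}|^2$ is $2S\alpha_k$. Substituting into \eqref{eq:Jexplicit},
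\[
\E J(\varphi)=\sum_{k\in\cK}\frac SN\,\nu\Big(\hW(k)\beta_k(u)\,e\cdot\nabla\varphi+\hW(k)^2\,e\cdot\nabla\big(\alpha_k(u)\,e\cdot\nabla\varphi\big)\Big)+O(P^{13}\e/N).
\]
Since $S/N=\Delta\tau\,|k|/L^3$, this is \eqref{eq:EJ}.

\begin{thebibliography}{99}
\bibitem{Balescu} R.~Balescu. Irreversible processes in ionized gases. \emph{Phys. Fluids} 3 (1960), 52--63.
\bibitem{BLB} T.~Bodineau and P.~Le Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. arXiv:2602.16440.
\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977), 101--113.
\bibitem{CGMT} J.~A.~Carrillo, T.~Gutleb, A.~Medaglia and Y.~Tang. A particle method for the space homogeneous Lenard--Balescu equation. arXiv:2611.30808.
\bibitem{DL} K.~Du and L.~Li. A collision-oriented interacting particle system for Landau-type equations and the molecular chaos. arXiv:2408.16252.
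\bibitem{Due} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382 (2021), 613--653.
\bibitem{DLB} M.~Duerinckx and C.~Le Bihan. Lenard--Balescu thermalization: rigorous derivation from a toy model. arXiv:2511.10778.
\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2 (2021), 27--69.
\bibitem{DW} M.~Duerinckx and R.~Winter. Well-posedness of the Lenard--Balescu equation with smooth interactions. \emph{Arch. Ration. Mech. Anal.} 247 (2023). Theorem numbers refer to arXiv:2111.13320.
\bibitem{FW} X.~Feng and Z.~Wang. Quantitative Kac's particle approximation for the Landau equation with Coulomb interactions. arXiv:2612.05077.
\bibitem{FFL} J.~Fritz, T.~Funaki and J.~L.~Lebowitz. Stationary states of random Hamiltonian systems. \emph{Probab. Theory Related Fields} 99 (1994), 211--236.
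\bibitem{JLL} S.~Jin, L.~Li and J.-G.~Liu. Random batch methods (RBM) for interacting particle systems. \emph{J. Comput. Phys.} 400 (2020), 108877.
\bibitem{JN} J.~Jung and T.~T.~Nguyen. Regular Lenard--Balescu equations in a periodic box. arXiv:2605.27802.
\bibitem{Klim} Yu.~L.~Klimontovich. \emph{The Statistical Theory of Non-Equilibrium Processes in a Plasma}. Pergamon Press, 1967.
\bibitem{Lanc} C.~Lancellotti. On the fluctuations about the Vlasov limit for $N$-particle systems with mean-field interactions. \emph{J. Stat. Phys.} 136 (2009), 643--665.
\bibitem{Lenard} A.~Lenard. On Bogoliubov's kinetic equation for a spatially homogeneous plasma. \emph{Ann. Physics} 10 (1960), 390--400.
\bibitem{NVW} A.~Nota, J.~J.~L.~Vel\'azquez and R.~Winter. Interacting particle systems with long-range interactions: scaling limits and kinetic equations. arXiv:2003.11605.
\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan and H.-T.~Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993), 523--560.
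\bibitem{Penrose} O.~Penrose. Electrostatic instabilities of a uniform non-Maxwellian plasma. \emph{Phys. Fluids} 3 (1960), 258--265.
\bibitem{SV} D.~W.~Stroock and S.~R.~S.~Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.
\bibitem{Sznitman} A.-S.~Sznitman. Topics in propagation of chaos. In \emph{Lecture Notes in Math.} 1464, Springer, 1991, 165--251.
\bibitem{Wormald} N.~C.~Wormald. Models of random regular graphs. In \emph{Surveys in Combinatorics, 1999}, Cambridge University Press, 239--298.
\end{thebibliography}

\end{document}
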